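# Sharp phase transition for the XY model on transitive graphs via a quantitative Ginibre inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lower bound, in terms of the two-point function, on the covariances that Ginibre's inequality asserts to be non-negative. We apply it to the XY model with arbitrary invariant finite-range ferromagnetic couplings on any transitive graph whose balls grow at least like $n^5$. For every $\beta$ below the onset of spontaneous magnetization, we show that

- the effect of the boundary on the magnetization decays exponentially fast, and so do spin correlations;
- the susceptibility is finite.

The proof needs no reflection positivity, small parameter, amenability or unimodularity. The only transitive graphs left out are those of polynomial growth of degree at most four. The conclusion is false in degree two. Degrees three and four, and in particular $\mathbb Z^3$, are not treated here.

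## 1 Introduction

### 1.1 A quantitative Ginibre inequality

To prove that a phase transition is sharp, one usually shows that correlations increase quickly with the inverse temperature. For percolation and for the Ising and Potts models, a graphical representation turns the derivative into a geometric quantity, which can then be bounded from below. Duminil-Copin, Raoufi and Tassion [DRT19] gave a general way of doing so, by extending the OSSS inequality to monotonic measures.

For the XY model, no monotonic representation is known that controls this derivative. Ginibre's inequality gives its sign. Our first result gives a bound on its size.

A *network* is a finite set $V$ with couplings $K_{uv}\ge0$ on the unordered pairs of distinct vertices. The XY model is the probability measure $\langle\cdot\rangle$ on $(\mathbb R/2\pi\mathbb Z)^V$ with density
$$\frac1Z\exp\Big(\sum_{uv}K_{uv}\cos(\theta_u-\theta_v)\Big)$$
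with respect to the uniform measure. Write $\theta_{uv}=\theta_u-\theta_v$ and $G(u,v)=\langle\cos\theta_{uv}\rangle$.

**Theorem 1.1.** *For any network and any vertices $o,x,u,v$,*
$$\mathrm{Cov}(\cos\theta_{ox},\cos\theta_{uv})\ \ge\ \frac12\Big(\sqrt{G(o,u)G(v,x)}-\sqrt{G(o,v)G(u,x)}\Big)^2 .$$

When $x$ is a ghost vertex, summing over the edges $uv$ shows that the logarithmic derivative of the magnetization dominates the Dirichlet energy of $\sqrt{G(o,\cdot)}$. This brings the isoperimetry of the graph into play.

The proof applies the Cauchy–Schwarz inequality to Ginibre's duplicated system [Gin70]. It has two precedents. Lebowitz [Leb77] bounded Ising covariances from below by differences of products of correlations. Regev and Stephens-Davidowitz [RS17] combined duplication with Cauchy–Schwarz for Gaussian measures on lattices.

### 1.2 Sharpness of the phase transition for the XY model

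Let $\mathbb G=(\mathbb V,\mathbb E)$ be an infinite, connected, transitive graph of finite degree $D$, with a distinguished vertex $0$. Let $(J_e)_{e\in\mathbb E}$ be positive couplings, invariant under a transitive group of automorphisms. Finite-range interactions are included by adding edges. Write $\Lambda_n(x)$ and $\partial\Lambda_n(x)$ for the ball and the sphere of radius $n$ around $x$, and omit $x$ when $x=0$.

Give each edge the coupling $\beta J_e$. Let $G_\beta$ be the increasing limit of the two-point functions of the balls $\Lambda_n$. The *wired* ball is obtained by identifying all the vertices of $\partial\Lambda_n$ with a single vertex $\mathfrak g$. Let $m_n(\beta)$ be the value of $G(0,\mathfrak g)$ in this network. It decreases to the spontaneous magnetization $m(\beta)$, and we set
$$\beta_c:=\sup\{\beta\ge0:\ m(\beta)=0\}.$$

**Theorem 1.2.** *Assume that $\inf_{n\ge1}|\Lambda_n|/n^5>0$, and let $\beta<\beta_c$. Then:*

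- *there exists $c_\beta>0$ such that $m_n(\beta)\le e^{-c_\beta n}$ for all $n\ge1$ and $G_\beta(0,x)\le e^{-c_\beta\,\mathrm{dist}(0,x)}$ for all $x$;*
- $\sum_{x\in\mathbb V}G_\beta(0,x)<\infty$.

The theorem covers every transitive graph of superpolynomial growth, including amenable groups of exponential or intermediate growth and nonunimodular graphs. It also covers polynomial growth of degree at least five.

**Earlier work.** Sharpness was proved for percolation and the Ising model in [AB87, ABF87] (see also [DT16]), and for the random-cluster and Potts models in [DRT19]. It was recently extended to general real-valued spins [PV26, EHL26]. In all these models the symmetry group is finite.

For continuous symmetry, the main non-perturbative tool has been the infrared bound [FSS76], which requires reflection positivity. High-dimensional estimates on the two-point function of spread-out XY models on $\mathbb Z^d$ appear in [DMPS26].

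**What is not proved.** Unlike in the discrete case, some hypothesis on the graph is necessary. On $\mathbb Z^2$ the magnetization always vanishes [Mer67], yet correlations decay only polynomially at low temperature [FS81]. One expects sharpness as soon as the growth is at least cubic, and $\mathbb Z^3$ is the case of greatest physical interest. Our argument does not reach it, because Section 4 needs two walks started far apart to avoid each other with good probability.

**Strategy.** We first use Theorem 1.1 to show that if $G_\beta$ had large level sets, then a slight increase of $\beta$ would produce a magnetization. This replaces the infrared bound. We then add weak couplings between distant vertices, at the cost of a negligible increase of $\beta$. If exponential decay failed, these couplings would make the finite-volume susceptibility grow faster than the first step allows.

**Organization.** Section 2 proves Theorem 1.1 and the classical inequalities that we need. Section 3 bounds $G_\beta$ for $\beta<\beta_c$. Section 4 proves Theorem 1.2.

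## 2 Proof of Theorem 1.1

For $\mathbf a\in\mathbb Z^V$, put $f(\mathbf a)=\langle\cos(\mathbf a\cdot\theta)\rangle$. Ginibre's inequalities [Gin70] state that $f(\mathbf a)\ge0$ and $\mathrm{Cov}(\cos(\mathbf a\cdot\theta),\cos(\mathbf b\cdot\theta))\ge0$. Hence $G$ increases when couplings are increased or vertices are identified. We refer to this as *monotonicity*. For instance, it gives
$$G_\beta(0,x)\le m_{\mathrm{dist}(0,x)}(\beta)\qquad(x\ne0).\tag{2.1}$$

Let $G_S$ be the two-point function of the network induced on $S\subset V$, and set
$$T(x,y,u,v)=\sum_{w\in V}G(x,w)G(y,w)G(u,w)G(v,w).$$

The next lemma is classical. Items (i) and (ii) are Simon–Lieb inequalities [Sim80, Lie80, Riv80]. Item (iii) combines the Gaussian inequality with a tree diagram bound in the spirit of [Aiz82, Frö82]. Item (iv) is a form of the inequalities of [KPV76]. We derive the exact versions that we need from the random walk representation of [BFS82].

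**Lemma 2.1.** *In any network, the following hold.*

(i) *If $x\ne y$, then $G(x,y)\le\frac12\sum_vK_{xv}G(v,y)$.*

(ii) *Let $A\subset S\subset V$. Assume that every path of positive couplings from $x$ to $y$ meets $A$, and stays in $S$ until it first does so. Then $G(x,y)\le\sum_{w\in A}G_S(x,w)G(w,y)$.*

(iii) $-2T(x,y,u,v)\le\langle\cos(\theta_x+\theta_y-\theta_u-\theta_v)\rangle-G(x,u)G(y,v)-G(x,v)G(y,u)\le0$.

(iv) *If $x,y\ne w$, then $0\le2\langle\sin\theta_{xw}\sin\theta_{yw}\rangle\le G_{V\setminus\{w\}}(x,y)$.*

(v) $G(x,y)\ge G(x,w)G(w,y)$.

**Proof.** For $r\in[0,1]^V$, let $z_u=\sqrt{r_u}e^{i\theta_u}$ and define
$$[F]_r=\int F(z)\,e^{\sum_{uv}K_{uv}\mathrm{Re}(z_u\bar z_v)}d\theta,\qquad Z(r)=[1]_r,\qquad G^r(x,y)=\frac{[z_x\bar z_y]_r}{Z(r)},$$
where $d\theta$ is the uniform probability measure. By Ginibre's inequalities, $Z(r)$ and $G^r$ increase with $r$, and $\partial_{r_v}\log Z(r)$ increases with $r_u$ for $u\ne v$. Therefore, for $0\le\ell\le r$,
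$$Z(r-\ell)/Z(r)\ \text{ is non-increasing in } r_v\text{ whenever }\ell_v=0.\tag{2.2}$$

For a polynomial $F$ in $z$ and $\bar z$, checking on monomials gives
$$\partial_{r_x}[z_xF]_r=[\partial F/\partial\bar z_x]_r+\tfrac12\sum_vK_{xv}[z_vF]_r.\tag{2.3}$$
Moreover $[z_xF]_r=0$ when $r_x=0$. Integrating (2.3) with $F=\bar z_y$, and using that $Z(r)G^r$ increases with $r$, proves (i).

Consider walks $\gamma=(x_0,\dots,x_k)$ from $x$ to $y$ with holding times $t_0,\dots,t_k>0$. Let $\ell_\gamma(v)$ be the total time spent at $v$, and let $\nu_{xy}$ be the measure $\prod_{i=1}^k\frac12K_{x_{i-1}x_i}\,dt_0\cdots dt_k$. Iterating the integrated form of (2.3) gives
$$[z_xF]_r=\sum_y\int_{\ell_\gamma\le r}[\partial F/\partial\bar z_y]_{r-\ell_\gamma}\,\nu_{xy}(d\gamma).\tag{2.4}$$
The remainder after $k$ steps is $O(C^k/k!)$, since the total time is at most $|V|$. In particular, the measure
$$\mu_{xy}(d\gamma)=\mathbf 1_{\ell_\gamma\le1}\frac{Z(1-\ell_\gamma)}{Z(1)}\nu_{xy}(d\gamma)$$
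has total mass $G(x,y)$.

Cut a walk upon its first arrival in a set $A$, say at $w$, and call the first piece $\gamma_1$. By (2.4), integrating over the second piece leaves the factor $\frac{Z(1-\ell_{\gamma_1})}{Z(1)}G^{1-\ell_{\gamma_1}}(w,y)$. Let $h(x,w)$ be the integral of $Z(1-\ell_{\gamma_1})/Z(1)$ over the first pieces. Then
$$\mu_{xy}[\gamma\text{ first meets }A\text{ at }w]\le h(x,w)G(w,y).$$
For $y=w$ this is an equality, because $\ell_{\gamma_1}(w)=0$. Hence $h(x,w)\le G(x,w)$.

In the setting of (ii), putting $r=0$ outside $S$ increases $h$, by (2.2). So $h(x,w)\le G_S(x,w)$, which proves (ii). Taking instead $A=\{w\}$ gives
$$\mu_{xy}[w\in\gamma]\le G(x,w)G(w,y).\tag{2.5}$$

By (2.4), the four-point function in (iii) equals
$$\int G^{1-\ell_\gamma}(y,v)\,\mu_{xu}(d\gamma)+\int G^{1-\ell_\gamma}(y,u)\,\mu_{xv}(d\gamma).$$
Monotonicity, (2.4) and (2.2) give
$$G(y,v)\ \ge\ G^{1-\ell_\gamma}(y,v)\ \ge\ \mu_{yv}[\gamma'\cap\gamma=\emptyset]\ \ge\ G(y,v)-\sum_{w\in\gamma}\mu_{yv}[w\in\gamma'].$$
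Together with (2.5), this proves (iii).

For (iv), fix $z_w=1$ by rotation invariance. Iterate (2.3) with $F=\bar z_y-z_y$, stopping the walks that reach $w$. The stopped walks contribute nothing, since $[F]_r=0$ by complex conjugation. Hence $2\langle\sin\theta_{xw}\sin\theta_{yw}\rangle=\mu_{xy}[w\notin\gamma]$, and (2.2) gives the upper bound.

Finally, write $\cos\theta_{xy}=\cos\theta_{xw}\cos\theta_{yw}+\sin\theta_{xw}\sin\theta_{yw}$. Then (v) follows from Ginibre's inequality and (iv). $\square$

**Proof of Theorem 1.1.** Take two independent copies $\theta,\theta'$ of the model, and substitute $\theta=\alpha+\alpha'$ and $\theta'=\alpha-\alpha'$. This is a surjective endomorphism of the torus, so it preserves the uniform measure. For real functions $\Phi,\Psi$, set
$$(\Phi,\Psi):=\frac1{Z^2}\iint\Phi(\alpha)\Psi(\alpha')\prod_{yz}e^{2K_{yz}\cos\alpha_{yz}\cos\alpha'_{yz}}\,d\alpha\,d\alpha'.$$
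Expanding the exponentials gives
$$Z^2(\Phi,\Phi)=\sum_{(n_{yz})}\ \prod_{yz}\frac{(2K_{yz})^{n_{yz}}}{n_{yz}!}\Big(\int\Phi(\alpha)\prod_{yz}\cos^{n_{yz}}\alpha_{yz}\,d\alpha\Big)^2,\tag{2.6}$$
so this symmetric bilinear form is positive semi-definite.

Let $c_{\mathbf s}(\alpha)=\cos(\mathbf s\cdot\alpha)$. If $\mathbf s\equiv\mathbf t$ modulo $2$, then $\mathbf s\cdot\alpha\pm\mathbf t\cdot\alpha'=\frac{\mathbf s\pm\mathbf t}2\cdot\theta+\frac{\mathbf s\mp\mathbf t}2\cdot\theta'$. By independence,
$$(c_{\mathbf s},c_{\mathbf t})=f\big(\tfrac{\mathbf s+\mathbf t}2\big)f\big(\tfrac{\mathbf s-\mathbf t}2\big).$$

Choose $\mathbf a=\mathbf 1_o-\mathbf 1_x$, $\mathbf b=\mathbf 1_u-\mathbf 1_v$ and $\mathbf t=\mathbf 1_o+\mathbf 1_x-\mathbf 1_u-\mathbf 1_v$, and let $\Phi=c_{\mathbf a-\mathbf b}-c_{\mathbf a+\mathbf b}$. Put $g_1=G(o,u)G(v,x)$ and $g_2=G(o,v)G(u,x)$. Then
$$(\Phi,\Phi)=2\,\mathrm{Cov}(\cos\theta_{ox},\cos\theta_{uv}),\qquad(\Phi,c_{\mathbf t})=g_1-g_2,\qquad(c_{\mathbf t},c_{\mathbf t})=f(\mathbf t)\le g_1+g_2,$$
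where the last inequality is Lemma 2.1(iii). We may assume $g_1+g_2>0$. Cauchy–Schwarz yields
$$(\Phi,\Phi)\ge\frac{(g_1-g_2)^2}{g_1+g_2}\ge(\sqrt{g_1}-\sqrt{g_2})^2.\qquad\square$$

**Remark 2.2.** We will use two further facts about these covariances. First, items (iii) and (v) give
$$\tfrac12(g_1+g_2)-2T(o,x,u,v)\ \le\ \mathrm{Cov}(\cos\theta_{ox},\cos\theta_{uv})\ \le\ \tfrac12(g_1+g_2)\ \le\ \frac{G(o,x)}{G(u,v)}.\tag{2.7}$$
Second, (2.6) shows that $Z^2\,\mathrm{Cov}$ increases with the couplings. So if $K'\le K$ and $\sum_{yz}(K_{yz}-K'_{yz})\le1$, then
$$\mathrm{Cov}_K(\cos\theta_{ox},\cos\theta_{uv})\ge e^{-2}\,\mathrm{Cov}_{K'}(\cos\theta_{ox},\cos\theta_{uv}).\tag{2.8}$$

## 3 A bound on the two-point function below $\beta_c$

From now on, $\mathbb G$ satisfies the hypothesis of Theorem 1.2. Constants $c,C>0$ may depend on $\mathbb G$, on $J$ and on the fixed inverse temperatures, but never on the scales.

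We use two published results on transitive graphs.

- *Isoperimetry* ([CS93]; see [LP16, Lemma 10.46] for general transitive graphs). Let $\rho(v)=\min\{n:|\Lambda_n|\ge v\}$. The edge boundary of any finite non-empty set $S$ satisfies $|\partial_ES|\ge|S|/(2\rho(2|S|))$.
- *Growth* [TT21, Theorem 1.3]. For every $K$ there exists $n_0$ such that, if $|\Lambda_{3n}|\le K|\Lambda_n|$ for some $n\ge n_0$, then the graph is quasi-isometric to a Cayley graph of a virtually nilpotent group.

Balls in a virtually nilpotent group grow like an integer power of the radius [Bas72]. So exactly one of the following holds:

**(P)** $cn^d\le|\Lambda_n|\le Cn^d$ for all $n\ge1$, for some integer $d\ge5$;

**(S)** $|\Lambda_{3n}|/|\Lambda_n|\to\infty$. In particular, $|\Lambda_n|$ grows faster than any power of $n$.

Set $\sigma=1/10$ in case (P) and $\sigma=1$ in case (S). Write
$$S_n(\beta)=\sum_{x\in\Lambda_n}G_\beta(0,x),\qquad\|G_\beta\|_{(n)}=\Big(\sum_{x\in\Lambda_n}G_\beta(0,x)^{7/4}\Big)^{4/7}.$$

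**Proposition 3.1.** *For every $\beta<\beta_c$, there exist $C$ and arbitrarily large $N$ such that*
$$S_N(\beta)\le N^C\qquad\text{and}\qquad\|G_\beta\|_{(N)}\le C(\log N)^\sigma.$$

We will bound the capacities of the level sets $A_t(\beta)=\{x:G_\beta(0,x)\ge t\}$. These sets are finite for $\beta<\beta_c$, by (2.1). Let $\mathcal E(\psi)=\sum_{uv\in\mathbb E}(\psi(u)-\psi(v))^2$. Let $\mathrm{cap}(A)$ be the infimum of $\mathcal E(\psi)$ over finitely supported $\psi:\mathbb V\to[0,1]$ equal to $1$ on $A$.

**Lemma 3.2.** *If $k>2$ and $|\Lambda_n|\ge cn^k$ for all $n$, then $\mathrm{cap}(A)\ge c_k|A|^{1-2/k}$ for every finite $A$. In case (S), we also have $\mathrm{cap}(A)\ge c|A|/L^2$ for all large $L$ and all $A\subset\Lambda_L$.*

**Proof.** Suppose that $|\partial_ES|\ge\lambda|S|^{1-1/k}$ for all finite $S\supset A$. Let $\psi$ be admissible for $A$, and set $p=2k/(k-2)$ and $a=1+p/2$. The co-area formula with Minkowski's inequality, followed by Cauchy–Schwarz, gives
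$$\lambda\|\psi\|_p^a=\lambda\|\psi^a\|_{k/(k-1)}\le\sum_{uv\in\mathbb E}|\psi^a(u)-\psi^a(v)|\le a\sqrt{D\,\mathcal E(\psi)}\,\|\psi\|_p^{p/2}.$$
Hence $\mathrm{cap}(A)\ge c_k\lambda^2|A|^{1-2/k}$. The first claim follows from the isoperimetric inequality.

For the second claim, $|\Lambda_{3^jL}|\ge27^j|A|$ for all $j\ge0$ once $L$ is large. So $\rho(2|S|)\le CL(|S|/|A|)^{1/3}$ for $S\supset A$, and we may take $k=3$ and $\lambda=c|A|^{1/3}/L$. $\square$

Taking $k=5$ and summing over dyadic values of $t$, we get for $K\ge1$ and $\tau\in(0,1]$:
$$t\,\mathrm{cap}(A_t(\beta)\cap\Lambda_n)\le K\ \text{ for all }t\in[\tau,1]\quad\Longrightarrow\quad\sum_{x\in A_\tau(\beta)\cap\Lambda_n}G_\beta(0,x)^{7/4}\le CK^{5/3}.\tag{3.1}$$

The next lemma is where the absence of magnetization enters.

**Lemma 3.3.** *For every $\beta<\beta_c$, there exist arbitrarily large $U$ such that*
$$t\,\mathrm{cap}(A_t(\beta))\le U^{11/10}\qquad\text{for all }t\in[e^{-U},1].$$

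**Proof.** Fix $\beta'\in(\beta,\beta_c)$ and $h>0$. In the wired ball $\Lambda_n$ at inverse temperature $b\in[\beta,\beta']$, add a coupling $h$ between $\mathfrak g$ and every other vertex. As $n\to\infty$, $G(0,x)$ decreases to a limit $G^h_b(x)\ge G_\beta(0,x)$. Likewise $G(x,\mathfrak g)$ decreases to a limit $M(b)>0$, which is independent of $x$ by transitivity and monotonicity. Since $m(\beta')=0$, we have $M(\beta')\to0$ as $h\to0$.

Identifying with $\mathfrak g$ everything outside two large disjoint balls around $0$ and $x$ shows that
$$\limsup_{x\to\infty}G^h_b(x)\le M(b)^2.\tag{3.2}$$

In finite volume, $\partial_bG(0,\mathfrak g)=\sum_{uv}J_{uv}\mathrm{Cov}(\cos\theta_{0\mathfrak g},\cos\theta_{uv})$. Keep a fixed finite set of edges, apply Theorem 1.1 and integrate in $b$. Let $n\to\infty$, and then let the set of edges increase to $\mathbb E$. Since $M$ is monotone, we obtain
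$$M'(b)\ge c\,M(b)\,\mathcal E\Big(\sqrt{G^h_b}\Big)\qquad\text{for almost every }b,\tag{3.3}$$
with $c$ independent of $h$.

Suppose that the conclusion fails for every $U\ge U_0$, where $U_0\ge1$. Let $Y(b)=-\log(4M(b)^2)$, and take $h$ so small that $Y\ge U_0$ on $[\beta,\beta']$. For each $b$, there is then $t\in[4M(b)^2,1]$ with $t\,\mathrm{cap}(A_t(\beta))>Y(b)^{11/10}$.

The function $\min\{1,(3\sqrt{G^h_b/t}-2)_+\}$ equals $1$ on $A_t(\beta)$, and it has finite support by (3.2). Therefore $\mathcal E(\sqrt{G_b^h})\ge Y(b)^{11/10}/9$.

By (3.3), the non-decreasing function $Y^{-1/10}$ has derivative at least $c$ almost everywhere. So $Y(\beta')^{-1/10}\ge c(\beta'-\beta)$, which is false for small $h$. $\square$

The bound of Lemma 3.3 is too weak for Section 4. We improve it by a second application of Theorem 1.1, with a weighted sum over $x$ in place of the ghost vertex.

**Lemma 3.4.** *Let $\beta<\beta'<\beta_c$. Let $n\ge1$ and $L\ge4n$ be integers with $e^{2-L/(2n)}S_L(\beta')\le\frac12$. Define*
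$$F(b)=\sum_{x:\ \mathrm{dist}(0,x)\le L/2}G_b(0,x)\,e^{-\mathrm{dist}(0,x)/n},\qquad\Delta=\log\frac{F(\beta')}{F(\beta)}.$$
*Then for every $t\in(0,1]$,*
$$t\,\mathrm{cap}(A_t(\beta)\cap\Lambda_n)\le C\Delta+Cn^{-2}\,t\,|A_{t/1024}(\beta')|.$$

**Proof.** Let $w_y(x)=e^{-\mathrm{dist}(y,x)/n}\mathbf 1_{\mathrm{dist}(y,x)\le L/2}$. For $b\in[\beta,\beta']$, put $B(y)=\sum_xG_b(y,x)w_0(x)$. By transitivity, $\sum_xG_b(y,x)w_y(x)=F(b)\ge1$ for every $y$.

For $y\in\Lambda_{2n}$, the triangle inequality gives
$$w_0\le e^2w_y+e^{2-L/(2n)}\mathbf 1_{\Lambda_L(y)}\qquad\text{and}\qquad w_y\le e^2w_0+e^{2-L/(2n)}\mathbf 1_{\Lambda_L(y)}.$$
Hence $F(b)/16\le B(y)\le16F(b)$. On $\Lambda_{2n}$, the function $\psi=\sqrt{G_b(0,\cdot)F(b)/B}$ is therefore within a factor $4$ of $\sqrt{G_b(0,\cdot)}$.

Sum Theorem 1.1 against $w_0(x)$, use the triangle inequality in $\ell^2(w_0)$, and pass to infinite volume as for (3.3). For almost every $b$,
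$$F'(b)\ge c\sum_{uv\subset\Lambda_{2n}}\Big(\sqrt{G_b(0,u)B(v)}-\sqrt{G_b(0,v)B(u)}\Big)^2\ge c\,F(b)\sum_{uv\subset\Lambda_{2n}}(\psi(u)-\psi(v))^2,$$
where both sums are over edges.

Now test the capacity with
$$\min\{1,(2-\mathrm{dist}(0,\cdot)/n)_+\}\cdot\min\{1,(8\psi/\sqrt t-1)_+\}.$$
This function equals $1$ on $A_t(\beta)\cap\Lambda_n$, and its second factor vanishes outside $A_{t/1024}(\beta')$. Thus
$$t\,\mathrm{cap}(A_t(\beta)\cap\Lambda_n)\le C(\log F)'(b)+Cn^{-2}\,t\,|A_{t/1024}(\beta')|.$$
Averaging over $b\in[\beta,\beta']$ finishes the proof. $\square$

In case (P) we also need the following form of Mermin's argument [Mer67].

**Lemma 3.5.** *In case (P), $m_n(\beta)^2\le Cn^{-2}S_n(\beta)$ for all $n\ge2$.*

**Proof.** Work in the wired ball of radius $k=\lfloor n/2\rfloor$ with $\theta_{\mathfrak g}=0$, and write its density as $e^{-H}/Z$. Set
$$\zeta_x=(1-\mathrm{dist}(0,x)/k)_+,\qquad X=\sum_x\zeta_x\sin\theta_x,\qquad\mathcal D=\sum_x\zeta_x\partial_{\theta_x}.$$
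Integration by parts gives $\langle\mathcal DX\rangle=\langle X\,\mathcal DH\rangle$ and
$$\langle(\mathcal DH)^2\rangle=\langle\mathcal D^2H\rangle\le C\mathcal E(\zeta)\le Cn^{d-2}.$$
By monotonicity, $\langle\mathcal DX\rangle=\sum_x\zeta_x^2\langle\cos\theta_x\rangle\ge cn^dm_n(\beta)$. By Lemma 2.1(iv), $\langle X^2\rangle\le Cn^dS_n(\beta)$. The claim follows from Cauchy–Schwarz. $\square$

**Proof of Proposition 3.1.** Fix $\beta'\in(\beta,\beta_c)$, and let $U$ be a large number given by Lemma 3.3 at $\beta'$.

*Case (S).* Let $L=\lfloor U/\log(D+1)\rfloor$, so that $|\Lambda_L|\le e^U$. For $t\ge e^{-U}$, Lemma 3.2 (with $k=202$ for the second bound) gives
$$|A_t(\beta')\cap\Lambda_L|\le CL^2U^{11/10}/t,\qquad|A_t(\beta')|\le C(U^{11/10}/t)^{101/100}.$$
Integrating the first bound over $t$ gives $S_L(\beta')\le L^5$. The second gives $t\,|A_{t/1024}(\beta')|\le L^{3/2}$ for $t\in[L^{-7},1]$.

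Lemma 3.4 applies with $n=N:=\lfloor L^{4/5}\rfloor$, and $\Delta\le5\log L$. So the hypothesis of (3.1) holds with $K=C\log N$ and $\tau=L^{-7}$. The vertices of $\Lambda_N$ where $G_\beta<\tau$ contribute at most $\tau^{3/4}L^5\le1$ to $\sum G_\beta^{7/4}$. Hence $\|G_\beta\|_{(N)}\le C\log N$, while $S_N(\beta)\le L^5\le N^7$.

*Case (P).* The bound on $S_N$ is trivial. Set
$$n=\lceil\exp(U^{1/10})\rceil,\qquad N_1=\lfloor e^{U/d}\rfloor,\qquad\tau=U^{-100}.$$
We show that one of $N=n$ and $N=N_1$ works.

For $t\ge e^{-U}$ we have $|A_t(\beta')|\le C(U^{11/10}/t)^{5/3}$, and therefore
$$\sum_{x\in\Lambda_{N_1}\setminus A_\tau(\beta)}G_\beta(0,x)^{7/4}\le CU^{11/6}\tau^{1/12}+|\Lambda_{N_1}|e^{-U}\le C.\tag{3.4}$$

Apply Lemma 3.4 with $L=n^2$. For $t\ge\tau$, its last term is at most $n^{-2}U^C\le1$. With (3.1) and (3.4), this gives
$$\|G_\beta\|_{(n)}\le C(1+\Delta),\qquad\text{where }\Delta\le\log|\Lambda_{n^2}|\le CU^{1/10}.\tag{3.5}$$
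If $\Delta\le(\log n)^{1/10}$, then $N=n$ works.

Assume instead that $\Delta>(\log n)^{1/10}\ge U^{1/100}$. For $1\le r\le n^2$, Lemma 3.2 with $k=d$ gives
$$S_r(\beta')\le1+C\int_0^1\min\Big\{r^d,\ (U^{11/10}/t)^{d/(d-2)}\Big\}dt\le CU^{11/10}r^2.$$
Thus $F(\beta')\le CU^{11/10}n^2$. Also $S_n(\beta)\le eF(\beta)=e^{1-\Delta}F(\beta')$. Lemma 3.5 now yields
$$m_n(\beta)^2\le CU^{11/10}\exp(-U^{1/100})<\tau^2.$$
By (2.1), $A_\tau(\beta)\subset\Lambda_n$. So (3.4) and (3.5) give $\|G_\beta\|_{(N_1)}\le CU^{1/10}\le C(\log N_1)^{1/10}$, and $N=N_1$ works. $\square$

## 4 Proof of Theorem 1.2

We start with the finite-size criterion of Simon and Lieb. For $k\ge1$, let
$$\varphi_k(\beta)=\sum_{x\in\partial\Lambda_k}G_{\Lambda_k}(0,x),$$
computed with the couplings $\beta J$.

**Lemma 4.1.** *If $\varphi_k(\beta)<1$ for some $k$, then both conclusions of Theorem 1.2 hold at $\beta$.*

**Proof.** Lemma 2.1(ii) and monotonicity give $m_n\le\varphi_km_{n-k}$ for $n>k$. Since $m_n\le m_1<1$, this and (2.1) prove the first item.

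For a finite set $\Lambda$, let $X=\max_{y\in\Lambda}\sum_{x\in\Lambda}G_\Lambda(y,x)$. Lemma 2.1(ii) also gives $X\le|\Lambda_k|+\varphi_kX$. So $X$ is bounded uniformly in $\Lambda$, which proves the second item. $\square$

The lower bound in (2.7) is useful only when $u$ and $v$ are far enough apart for the tree diagram to be small. Separating two points in order to make a diagram small is an idea of Aizenman and Newman [AN84]. Here we do it by enlarging the network.

**Proof of Theorem 1.2.** Fix $0<\beta_0<\beta_1<\beta_c$. By Lemma 4.1, it suffices to derive a contradiction from the assumption
$$\varphi_k(\beta_0)\ge1\qquad\text{for all }k\ge1.\tag{4.1}$$

Let $N$ be a large integer given by Proposition 3.1 at $\beta_1$. Let $R$ be minimal such that $W:=|\Lambda_R|\ge(\log N)^{20\sigma}$. Then $W\le(D+1)(\log N)^{20\sigma}$, and $R\le\sqrt{\log N}$ in both cases (P) and (S). Set
$$\delta=\frac1{DW^2},\qquad\kappa=(\delta/4)^R,\qquad s_0=\frac{\kappa^2}{2W}.$$
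Both $\kappa$ and $s_0$ are $N^{-o(1)}$.

A single edge of coupling $\delta$ has correlation at least $\delta/4$. So two vertices joined by a path of at most $R$ edges, each of coupling at least $\delta$, have correlation at least $\kappa$.

**The enlarged network.** For $n\ge R$ and $s\in[0,s_0]$, define a network $\mathcal N_n$ as follows. Start from $\Lambda_n$ with the couplings $\beta_0J$, and call its vertices *old*. For each $y\in\Lambda_{n-R}$:

- add a copy $H_y$ of the ball $\Lambda_R(y)$, with coupling $\delta$ on each of its edges;
- identify the centre of $H_y$ with $y$, and call the other vertices of $H_y$ *new*;
- for each $v\in\Lambda_R(y)\setminus\{y\}$, join its copy $v_y\in H_y$ to $v$ by a coupling $s$.

Let $\chi_n(s)$ be the sum of $G(0,x)$ over the old vertices $x$ of $\mathcal N_n$.

Identifying each $v_y$ with $v$ adds at most $\delta W\le1/W$ to the coupling of each edge of $\mathbb G$. For large $N$, monotonicity therefore gives $G\le G_{\beta_1}$ between old vertices. With (4.1), we get
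$$n\le\chi_n(s)\le N^C\qquad\text{for }R\le n\le N.\tag{4.2}$$

**Bounding the tree diagram.** Fix $n$ with $R\le n\le N/8$, and let $G$ denote the two-point function of $\mathcal N_{4n}$. We claim that every vertex $w$, old or new, satisfies
$$\sum_{x\in\Lambda_{4n}}G(w,x)\le\chi_{8n},\qquad\|G(w,\cdot)\|_{\ell^{7/4}(\Lambda_{4n})}\le C(\log N)^\sigma,\tag{4.3}$$
and that the sum of $G(0,w)$ over all vertices $w$ is at most $2\chi_{8n}$.

For old $w$, the first bound holds because $\mathcal N_{4n}$ is contained in the translate of $\mathcal N_{8n}$ centred at $w$. The second follows from Proposition 3.1.

The couplings at a new vertex sum to at most $2W^{-2}$. Fix an old vertex $x$, and apply Lemma 2.1(i) at the new vertex of $H_y$ that maximizes $G(\cdot,x)$. This shows that every new $w\in H_y$ satisfies
$$G(w,x)\le W^{-2}\max_{p\in\Lambda_R(y)}G(p,x)\le W^{-2}\sum_{p\in\Lambda_R(y)}G(p,x).$$
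So (4.3) holds for new vertices too. Each $H_y$ has at most $W$ vertices, and each $p$ lies in at most $W$ of the balls $\Lambda_R(y)$. Hence the new vertices contribute at most $\chi_{4n}$ to $\sum_wG(0,w)$. The claim is proved.

The kernel $\mathbf 1_{\mathrm{dist}(y,v)\le R}$ has norm $1$ from $\ell^1$ to $\ell^\infty$, and norm at most $W$ on $\ell^2$. By the Riesz–Thorin theorem, its norm from $\ell^{7/4}$ to $\ell^{7/3}$ is at most $W^{6/7}$. Combining this with the claim,
$$\sum_{x\in\Lambda_{4n}}\sum_{y\in\Lambda_n}\sum_{v\in\Lambda_R(y)}T(0,x,y,v)\le C\chi_{8n}^2W^{6/7}(\log N)^{2\sigma}\le\varepsilon_NW\chi_{8n}^2,\tag{4.4}$$
where $\varepsilon_N=C(\log N)^{-6\sigma/7}$ tends to $0$.

**The differential inequality.** Fix $y\in\Lambda_n$. Let $G^y$ and $\mathrm{Cov}^y$ refer to the network in which the couplings $s$ attached to $H_y$ are removed.

For any values of these couplings, $G(v_y,v)\ge\kappa^2$. By the upper bound in (2.7), the derivative of $\log G(p,p')$ in each of them is at most $\kappa^{-2}$, for any vertices $p,p'$. Since $Ws_0\kappa^{-2}=\frac12$,
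$$\tfrac12G\le G^y\le G.\tag{4.5}$$

After the removal, $H_y$ meets the rest of the network only at $y$. So $\theta_{v_y}-\theta_y$ is symmetric and independent of the old spins. Using (2.8), we get for every old $x$
$$\mathrm{Cov}(\cos\theta_{0x},\cos\theta_{v_yv})\ \ge\ e^{-2}\,G^y(v_y,y)\,\mathrm{Cov}^y(\cos\theta_{0x},\cos\theta_{yv})\ \ge\ e^{-2}\kappa\,\mathrm{Cov}^y(\cos\theta_{0x},\cos\theta_{yv}).$$
By (2.7) and (4.5),
$$\mathrm{Cov}^y(\cos\theta_{0x},\cos\theta_{yv})\ge\tfrac18G(0,y)G(v,x)-2T(0,x,y,v).$$
This also holds for $v=y$, where the left side vanishes.

The derivative $\chi_{4n}'(s)$ is the sum of the non-negative covariances $\mathrm{Cov}(\cos\theta_{0x},\cos\theta_{v_yv})$ over all $x$, $y$ and $v$. Keep only the terms with $y\in\Lambda_n$. By monotonicity and transitivity,
$$\sum_{y\in\Lambda_n}G(0,y)\ge\chi_n\qquad\text{and}\qquad\sum_{x\in\Lambda_{4n}}G(v,x)\ge\chi_n\ \text{ for }v\in\Lambda_{2n}.$$
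Together with (4.4), this gives
$$\chi_{4n}'(s)\ \ge\ e^{-2}\kappa W\Big(\tfrac18\chi_n(s)^2-2\varepsilon_N\chi_{8n}(s)^2\Big).\tag{4.6}$$

**Conclusion.** Let $I$ be the set of powers of $8$ in $[\sqrt N,N/8]$. Its cardinality is of order $\log N$. By (4.2), $\prod_{n\in I}\chi_{8n}(s)/\chi_n(s)\le N^C$. Hence there is a constant $C_*$, independent of $N$ and $s$, such that for each $s$ some $n\in I$ satisfies $\chi_{8n}(s)\le C_*\chi_n(s)$.

For this $n$ and for large $N$, (4.6) and (4.2) give $(\log\chi_{4n})'(s)\ge c\kappa\chi_n(s)\ge c\kappa\sqrt N$. The derivatives at the other scales are non-negative, so
$$\frac d{ds}\sum_{n\in I}\log\chi_{4n}(s)\ge c\kappa\sqrt N\qquad\text{for all }s\in[0,s_0].$$
Integrating and using (4.2) again, we find
$$c\,\kappa s_0\sqrt N\le C(\log N)^2.$$
Since $\kappa s_0=N^{-o(1)}$ and $N$ can be taken arbitrarily large, this is impossible. So (4.1) fails, and the theorem follows. $\square$
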